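# Kempe equivalence of edge-colourings of multigraphs at the threshold χ′+1

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Graphs are finite and loopless, and **may have parallel edges**. A *q-colouring* is a proper edge-colouring with colours from {1,…,q}; colour classes may be empty. An *(a,b)-chain* is a component of the spanning subgraph formed by the edges coloured a or b. A *Kempe change*, or *swap*, exchanges a and b on one chain.

Two q-colourings are *equivalent* if they are connected by swaps within {1,…,q}. Swaps can permute the colours, exchange the colours of parallel edges, and recolour an edge with a colour missing at both its ends.

There are two basic conjectures.

* **(V)** (Vizing [13]) Every colouring is equivalent to one using χ′ colours.
* **(M)** (see Mohar [10] and Narboni [11]) For every q>χ′, all q-colourings are equivalent.

Clearly (M) implies (V).

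### Previous results

For simple graphs, Mohar [10] proved (M) for q≥χ′+2. After work on bipartite graphs [1], small maximum degree [2,9] and triangle-free graphs [3], Narboni [11] proved both conjectures for all simple graphs.

Vizing asked his question for multigraphs. There, McDonald, Mohar and Scheide [9] proved the equivalence of all (Δ+1)-colourings when Δ≤3, and of all 6-colourings when Δ=4.

Let e(U) be the number of edges inside U. Let ω be the maximum of ⌈2e(U)/(|U|−1)⌉ over odd sets U with |U|≥3. The Goldberg–Seymour theorem, proved by Chen, Jing and Zang [5], states that χ′≤max{Δ+1,ω}. Algorithmic proofs have been given by Jing [6] and by Chen, Hao, Yu and Zang [4].

### Results

The main result proves (M) whenever χ′ exceeds Δ by a suitable sublinear amount.

**Theorem A.** If χ′ ≥ Δ + (χ′)^{3/4} + 1, then all q-colourings are equivalent for every q>χ′.

The condition q>χ′ is sharp. Take K₅ with every edge of multiplicity t, so that χ′=5t and Δ=4t. Repeat each class of a 5-colouring of K₅ t times. Any two classes are then parallel or form a Hamilton path, so swaps preserve the underlying decomposition of K₅. There are six such decompositions [9].

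Call U *q-tight* if |U| is odd and e(U)=q(|U|−1)/2. In any q-colouring, each colour is then *near-perfect* on U: its edges inside U cover all but one vertex of U. The main tool says that tight sets are the only obstruction to making two vertices miss the same colour.

**Theorem B.** Let G be q-colourable with Δ≤q−1. Let x,y be distinct vertices with d(x)≤q−2. Exactly one of the following holds.

1. Some q-tight set contains x and y.
2. Every q-colouring is equivalent to one in which x and y miss a common colour.

**Corollary C.** The following hold for every multigraph.

1. If q≥k≥max{Δ+1,ω}, every q-colouring is equivalent to a k-colouring.
2. If q≥χ′+2, all q-colourings are equivalent.
3. If only one vertex has degree Δ, then χ′=max{Δ,ω} and (V) holds.

**What is new, and what remains open.** To my knowledge, Theorem A, the case d(y)=q−1 of Theorem B, and C(3) are new. The algorithms of [4,6] work by Kempe changes, so the rest of Theorem B, and with it C(1) and C(2), should be regarded as implicit there. No result of [4,5,6] is assumed below. In particular, this paper contains a short complete proof of the Goldberg–Seymour theorem.

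I do not settle the conjectures in full. (V) remains open only when χ′=Δ and the initial palette has exactly Δ+1 colours. (M) remains open only when q=χ′+1 and χ′ is below the bound of Theorem A.

**Credit.** Section 2 builds on Kierstead's paths [7] and Tashkinov's trees [12]. Stable colourings, reserved colours, the three-ray argument and the two kinds of extension in §2.3 come from [5] and the work leading to it. The simplification here is to add one vertex at a time, choosing the reserved colours afresh at each step.

## 2. Proof of Theorem B

The two alternatives exclude each other because every colour is near-perfect on a tight set. Suppose alternative 2 fails. Fix an equivalence class 𝒞 in which x and y never miss a common colour. All colourings in this section belong to 𝒞. We will find a tight set containing x and y.

### 2.1 Frames

Write m_ψ(v) for the nonempty set of colours missing at v under ψ. Write m_ψ(X) for the union of these sets over v∈X, and ∂X for the set of edges leaving X. An *(a,b)-path* is a chain that is a path, possibly a single vertex. Its ends are its vertices that miss a or b.

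Under a given colouring:

* X is *elementary* if no colour is missing at two vertices of X;
* a pair {a,b} is *coherent on X* if at most one (a,b)-path meets X;
* X is *clean* if it is elementary and every pair of colours from m_ψ(X) is coherent on X.

Counting ends gives the first fact below, and the second follows from the first.

**(F1)** Let X be elementary and a,b∈m_ψ(X). Then {a,b} is coherent on X if and only if every (a,b)-path with an end outside X avoids X.

**(F2)** Let X be clean, and let u∉X be joined to X by an edge whose colour is in m_ψ(X). Then u misses no colour of m_ψ(X).

If neither a nor b occurs on ∂X, we may *exchange a and b outside X*. This is a sequence of swaps on chains avoiding X.

A *frame* is a triple F=(φ,R,Ω), consisting of a colouring, a vertex set and a set of colours. Put

A=m_φ(R) and Π=Ω∖A.

Let [F] be the set of ψ∈𝒞 such that:

* m_ψ(v)=m_φ(v) for every v∈R;
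* for each c∈Ω, the same edges meeting R have colour c under ψ and under φ.

A swap preserves [F] if its chain avoids R. It also preserves [F] if its chain has no end in R and both its colours lie outside Ω.

We use the following terms for frames.

* F is *clean* if R is clean under every ψ∈[F].
* A colour γ∈A is *universal* if every pair containing γ is coherent on R under every ψ∈[F].
* F is *rigid* if it is clean and all colours of A are universal.
* A vertex z∉R is *safe* if it misses no colour of A under any ψ∈[F].

By (F2), if F is clean, then the outer end of any edge of ∂R with colour in A∩Ω is safe.

Fix a safe vertex z and a set Γ⊆A. A *Γ-extension* under ψ∈[F] is a set X_t=R∪{v₁,…,v_t} built from distinct vertices outside R as follows. We have v₁=z, and for i≥2 the vertex v_i is joined to X_{i−1} by an edge e_i with colour in m_ψ(X_{i−1})∖Γ. The maximal ∅-extension is unique as a set, and is called the *closure* of R+z under ψ.

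### 2.2 Extending a frame

**Lemma 1.** Let F be clean, z safe, and Γ⊆A with |Γ|=2|Π|+2. Suppose that all colours of Γ are universal, or that Ω⊆A∖Γ. Then every Γ-extension under every ψ∈[F] is clean.

**Proof.** Either hypothesis gives:

**(H)** If γ∈Γ and c∉A, then swapping a (γ,c)-path with no end in R preserves [F].

We use induction on t, starting from X₀=R. Write X=X_t, X⁻=X_{t−1} and v=v_t.

*Step 1: X is elementary.* This is safety if t=1, and (F2) for X⁻ otherwise. It holds under every colouring in [F] for which X is a Γ-extension.

*Step 2: harmless swaps.* Call a swap *harmless* if it preserves [F], the missing sets in X and the colours of the edges e_i.

Let γ∈Γ and θ∈m_ψ(v). Neither colour occurs on any e_i. The (γ,θ)-path from v must end at the vertex of R missing γ, since otherwise swapping it, by (H), would contradict Step 1.

Consequently, if u∉X misses c, then swapping the (c,c′)-path from u is harmless in both of these cases:

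* (a) c,c′∈m_ψ(X⁻). Here the path avoids X⁻, by induction and (F1).
* (b) One colour lies in Γ and the other in m_ψ(v). Here the path avoids v.

Fix distinct γ₀,γ₁∈Γ and an edge g meeting X. Suppose u∉X misses c∈m_ψ(X). At most one harmless swap makes u miss γ₀. If g then has colour γ₀, we can make u miss γ₁ without changing g:

* If g meets X⁻, swap (γ₀,γ₁) at u.
* Otherwise g meets v. Swap (γ₀,θ) and then (θ,γ₁) at u, where θ∈m_ψ(v).

So we can make u miss a colour γ∈{γ₀,γ₁} that differs from the colour of g. Only c,θ,γ₀,γ₁ are involved.

*Step 3: no vertex u∉X missing a colour of m_ψ(X) is joined to X by an edge g with colour in m_ψ(X).*

Suppose there is such a vertex. By Step 2 we may assume that u misses γ₀.

If g meets v, make u miss some θ∈m_ψ(v), and recolour g with θ. Now v misses a colour that is missing in X⁻, contrary to Step 1.

If g meets X⁻, then by (F2) its colour is some θ∈m_ψ(v). Swap (γ₀,θ) and then (θ,γ₁) at u. Now g has colour γ₀ and u misses γ₁, contrary to (F2).

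*Step 4: tails.* Suppose a pair {a,b}⊆m_ψ(X) is not coherent on X. Name the colours of Γ as γ₀, γ₁ and π⁻,π⁺ (π∈Π), so that neither a nor b is one of the colours π^±.

Consider any ψ∈[F] under which X is a Γ-extension. Take a path z₀z₁…z_p, with p≥1, in which only z₀ belongs to X. Let g_i be its edge z_{i−1}z_i, and put

B₀ = m_ψ(X) ∖ {π^± : π∈Π},

B_i = B_{i−1} ∪ m_ψ(z_i) ∪ {π^± : π∈Π∩m_ψ(z_i)}.

Call the path a *tail* if:

* ψ(g_i)∈B_{i−1} for every i;
* ψ(g_{i+1})≠π⁺ whenever 1≤i<p and π∈Π∩m_ψ(z_i);
* z_p misses a colour that is missing in Y=X∪{z₁,…,z_{p−1}}.

By (F1), a terminal segment of some (a,b)-path is a tail. Choose ψ and a tail with p minimum. Then Y is elementary, and p≥2 by Step 3.

> **Claim.** Let 1≤j<p and θ∈m_ψ(z_j). Let c be missing in X∪{z₁,…,z_{j−1}} and absent from g₁,…,g_j. Assume either that c∈Γ, or that c∉m_ψ(X) and c,θ∉Π. If z_p misses c or θ, then swapping (c,θ) at z_p preserves [F], the missing sets in Y, and the colours of the e_i and of g₁,…,g_{j+1}.

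Indeed, neither colour occurs on the e_i or on g₁,…,g_j. Any (c,θ)-path with no end in R can be swapped within [F], either by (H) or because c,θ∉Ω. The path from z_j must therefore end at the vertex of Y missing c, since otherwise swapping it would give a tail of length j. This path contains g_{j+1} if that edge has colour c. The path from z_p is a different one. This proves the claim.

Let c∈m_ψ(Y) be missing at z_p. We will make z_p miss a colour of m_ψ(z_{p−1}), while the path remains a tail. If c∈Γ is absent from g₁,…,g_{p−1}, the claim with j=p−1 does this at once.

Otherwise choose θ_i∈m_ψ(z_i) for 1≤i<p, and form the list

γ, θ₁, …, θ_{p−1}.

In this list, replace each θ_i∈Π by the three entries θ_i⁻, θ_i, θ_i⁺. We arrange for z_p to miss an entry as follows.

* If c∈B₀, use Step 2 to make z_p miss some γ∈{γ₀,γ₁} that is absent from g₁. Only colours of B₀ are exchanged, so we still have a tail.
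* If c∉B₀, then c is missing at some z_i with 1≤i<p, or c=π^± with π missing at some z_i with 1≤i≤p−2. Choose θ_i so that c is an entry.

Now move along the list until θ_{p−1} is reached, each time swapping two consecutive entries at z_p. There are two kinds of step.

If one of the two entries is some θ_j, take the largest such j and apply the claim. Its absence hypothesis holds because θ_{j−1} is missing at an end of g_j, because θ_{j−1}⁺ is excluded from g_j by definition, and because γ is absent from g₁. Both colours lie in B_j, and only tail edges after g_{j+1} change. So we still have a tail.

Otherwise the entries are θ_j⁻ and one of γ, θ_{j−1}⁺. The swap is harmless by (a). Neither colour occurs on g₁,…,g_j, and both are permitted on all later edges. Again we still have a tail.

Since Y is elementary, none of these swaps changes a missing set at z₁,…,z_{p−1}.

Finally, z_{p−1} and z_p miss a common colour. Give that colour to g_p. Then z_{p−1} misses the old colour of g_p, which is also missing in Y−z_{p−1}. This is a tail of length p−1, a contradiction. ∎

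**Lemma 2.** Let z be safe for F, let Γ⊆A, and suppose that all Γ-extensions under all ψ∈[F] are clean. Suppose also that |R|=1, or that A∖Γ contains a universal colour. Then on every Γ-extension X, every pair {β,δ} with β∈m_ψ(X)∖Γ is coherent.

**Proof.** Take a counterexample. We may assume X is maximal, so no colour of m_ψ(X)∖Γ occurs on ∂X. Since X is clean, δ∉m_ψ(X).

Exactly one end of a (β,δ)-path lies in X. So there are three disjoint *rays*: terminal segments of (β,δ)-paths that start with a δ-edge of ∂X and never return to X. Choose the counterexample and the rays so that their total length is minimum.

By exchanging colours outside X, we may replace β with any colour of m_ψ(X)∖Γ. If all three rays start in R, replacing β with a universal colour gives a contradiction.

So let v_j be the last starting vertex in the order of X. Arrange that β∈m_ψ(v_j). The ray from v_j is now a whole chain avoiding R. Swap it, obtaining ψ′∈[F] in which v_j misses δ. Extend X_j to a maximal Γ-extension X′ under ψ′. It contains the first edges of the other two rays.

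If β∈m_{ψ′}(X′), then X′ contains all three rays. Their three far ends and v_j each miss β or δ, contradicting elementarity.

Hence β∉m_{ψ′}(X′), and the far ends lie outside X′. The old rays therefore contain three rays of X′, with the roles of β and δ reversed and with smaller total length. This is a contradiction. ∎

Call (F,z) a *seed* if z is safe and the following holds: for every ψ∈[F], if T is the closure of R+z under ψ, then the frame (ψ,T,Ω∪m_ψ(T)) is rigid.

**Lemma 3.**

* (a) For φ∈𝒞, the frame (φ,{x},∅) and the vertex y form a seed.
* (b) If F is clean, A⊆Ω, at least 2|Π|+3 colours are universal, and z is safe, then (F,z) is a seed.

**Proof.** (a) The vertex y is safe by the choice of 𝒞. We show by induction that every ∅-extension X_t under any ψ is clean. For t=1, apply Lemma 1 with two colours missing at x.

To pass from X_t to X_{t+1}, let Ω consist of the colours of e₂,…,e_{t+1}. The frame (ψ,X_t,Ω) is clean by induction, and v_{t+1} is safe for it. At least t+2 colours are missing in X_t, while |Ω|≤t. So Lemma 1 applies, with Γ a pair of missing colours outside Ω.

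Rigidity now follows from Lemma 2 with R={x} and Γ=∅.

(b) Let ψ∈[F] and β∈m_ψ(R+z). Choose Γ to consist of 2|Π|+2 universal colours other than β. Lemmas 1 and 2 show that the frame (ψ,R+z,Ω∪m_ψ(z)) is clean and that β is universal for it. As β was arbitrary, this frame is rigid.

The new frame again satisfies the hypotheses of (b), and the next vertex of the closure is safe for it. Repeat until the closure is reached. ∎

### 2.3 Growing a tight set

Assume that no tight set contains x and y. We construct an infinite chain {x}=T₀⊊T₁⊊T₂⊊…, which is absurd.

Stage n≥1 begins with a seed (F′_{n−1},z_n). Its frame has vertex set T_{n−1} and colour set Ω′_{n−1}. The first seed is given by Lemma 3(a).

Choose φ_n∈[F′_{n−1}] so that the closure T_n of T_{n−1}+z_n is **as large as possible**. Order the vertices as they were added, and set

A_n=m_{φ_n}(T_n), Ω_n=Ω′_{n−1}∪A_n, F_n=(φ_n,T_n,Ω_n).

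Then F_n is rigid and [F_n]⊆[F′_{n−1}]. The construction will maintain |Ω_n∖A_n|≤n−1.

Every colour of A_n is near-perfect on T_n, so |T_n| is odd. Every other colour occurs an odd number of times on ∂T_n. Call a colour *defective* if it occurs there at least three times. The colours that are not defective are near-perfect on T_n. Since T_n is not tight, a defective colour exists.

We next show that |T₁|≥5. Suppose T₁={x,y,u} and δ is defective. For a colour a missing at x, let b be the last vertex of T₁ on the (a,δ)-path from x. Exchange a with a colour missing at b outside T₁, and swap the ray from b.

Now b misses δ. Also, x still misses one of its original colours, and that colour occurs on an edge yu. The closure of {x,y} therefore contains u and the outer end of another δ-edge. After permuting the colours to restore the missing set of x, this contradicts the maximality of T₁.

Since the sets T_n are odd and strictly increasing,

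|T_n|≥2n+3 and |A_n|≥2n+4. (1)

Let w be the **last** vertex of T_n incident with a boundary edge of a defective colour. Let f=wz be such an edge, and δ its colour. The frame F⁺=(φ_n,T_n,Ω_n∪{δ}) is rigid.

**Case 1: z is safe for F⁺.** Put F′_n=F⁺ and z_{n+1}=z. This is a seed by (1) and Lemma 3(b).

**Case 2: z is not safe for F⁺.** By (F1), there is φ∈[F⁺] in which z and w miss a common colour α. Recolour f with α, obtaining φ′. Put

F′_n=(φ′,T_n,Ω_n∪{δ}),

and let z_{n+1} be the outer end of another δ-edge of ∂T_n. The colours missing in this frame are (A_n∖{α})∪{δ}. We prove below that every ψ∈[F′_n] has two properties.

* **(P1)** The (α,δ)-path Z from w meets T_n only in w. Hence swapping Z gives a colouring in [F⁺].
* **(P2)** For every β∈A_n∖{α}, the pair {β,δ} is coherent on T_n.

These properties complete the stage. Let β∈A_n∖{α}. For c∉{α,δ}, the pair {β,c} is coherent by (P1) and the rigidity of F⁺. The pair {β,α} is coherent because both colours are near-perfect on T_n.

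Together with (P2), this shows that F′_n is clean and has at least 2n+3 universal colours. At most n colours of its colour set are not missing. Lemma 3(b) then gives the next seed.

**Proof of (P1) and (P2).** Fix ψ∈[F′_n]. Let j be such that w∈T_j∖T_{j−1}; we have j≥1 because w≠x. Put Σ=A_j∪…∪A_n.

*Every colour of Σ is near-perfect on T_n under φ_n.* A colour c∈A_i is near-perfect on T_i at stage i. Its edges inside T_i are the same in φ_i,…,φ_n, because c∈Ω_i. So for i≥j, at most one c-edge of ∂T_n meets T_j. By the choice of w, the colour c is not defective. In particular, δ∉Σ.

*Returning to stage j.* By (P1) at the earlier stages, swaps with both colours in Σ transform φ into some φ°∈[F_j]. We imitate these swaps starting from ψ.

The colourings φ and ψ have the same Σ-coloured edges inside T_n. For any two colours of Σ, these edges form cycles and exactly one path. Proceed as follows.

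* If the swap applied to φ avoids T_n, do nothing.
* If it swaps one of the cycles, swap the same cycle.
* If its chain contains the path, swap all chains of those two colours except the cycles inside T_n.

Let ψ°∈𝒞 be the result. On the edges not inside T_n, it equals σ∘ψ for a permutation σ of Σ. Put α°=σ(α).

The colourings ψ° and φ° have the same missing sets in T_n, and agree on the edges meeting T_n with colours in Ω_n∪{δ}, with one exception. Under ψ°, the edge f has colour α°, and w misses δ instead of α°. Since w∉T_{j−1}, we have ψ°∈[F′_{j−1}].

Let U be the initial segment of T_j ending at w. Let T′ be the closure of T_{j−1}+z_j under ψ°. Then T′ is elementary and contains U. Every δ-edge of ∂T_n meets U, so both its ends lie in T′. In particular, T′⊄T_j.

*Proof of (P2).* If it fails, some (β,δ)-ray leaves T_n along a δ-edge. Under ψ° it is a (σ(β),δ)-ray. Exchange σ(β) with a colour missing at x outside T_n.

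The resulting colouring is still in [F′_{j−1}]. Its closure of T_{j−1}+z_j contains U, and hence the whole ray. The far end of the ray shares a missing colour with x or w. This contradicts elementarity.

*Proof of (P1).* The colour α° is not missing in T′. Otherwise T′ would contain all the edges used to build T_j, giving T′⊋T_j, contrary to maximality.

Suppose Z returns to T_n. Then so does the (α°,δ)-path Z° from w under ψ°. Its far end lies outside T_n∪T′.

The only α°-edge of ∂T_n is f. So Z° leaves T_n for the last time along a δ-edge, whose outer end lies in T′. Therefore, if b is the last vertex of Z° in T′, the terminal segment P starting at b avoids T_n.

Take β missing at b. Exchange β and δ outside T′, and then swap P, which has become a whole (β,α°)-path. The resulting colouring ξ belongs to [F′_{j−1}].

Let T″ be the closure of T_{j−1}+z_j under ξ. It is elementary. Inside T′, only the missing set of b has changed, so T″ contains U and b. Under ξ, the vertex w misses δ and b misses α°.

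We show that T_j⊆T″ by following the order of T_j. Suppose the next edge used to build T_j has colour c under φ°, and that c is missing under φ° at an earlier vertex v∈T″. Note that c≠δ.

* If c=α°, the edge still has colour α° under ξ, and this colour is missing at b.
* If c=β, then v∉T′, because b∈T′ misses β under ψ°. So v and w both miss δ under ξ, which is impossible.
* Otherwise, the edge still has colour c and v still misses c.

Thus the next vertex belongs to T″. We conclude that T″⊇T_j∪{b}, contradicting the maximality of T_j.

This proves (P1), and with it Theorem B. ∎

## 3. Proof of Corollary C

We prove (1) and (3) together. Suppose k≥max{Δ,ω} and at most one vertex has degree k. Take a q-colouring with q>k. If some vertex has degree k, permute the colours so that an edge at that vertex has a colour above k, and treat that edge last.

Recolour the edges with colours above k one at a time. Let xy be the next such edge, named so that d_G(x)≤k−1. Let G′ consist of the edges whose colours are currently at most k.

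Then Δ(G′)≤k−1 and d_{G′}(x)≤k−2. No k-tight set of G′ contains x and y, since ω(G)≤k. By Theorem B, swaps in G′ make x and y miss a common colour, which we give to xy. These are also swaps in G.

Starting with all edges coloured differently shows that χ′≤k. This proves (1), (3) and the Goldberg–Seymour theorem.

Call G *k-good* if all its (k+1)-colourings are equivalent. The next argument is due to Mohar [10].

**Lemma 4 (peeling).** Let Z be the union of r classes of a k-colouring of G, with Δ(Z)≤r−1. If Z is r-good, then G is k-good.

**Proof.** Use induction on k−r. Let M be one of the other classes. The graph G−M is (k−1)-good by induction.

Since Δ(G)≤k−1, part (1) lets us empty colour k+1 in any (k+1)-colouring. We can then recolour M with k+1. Any two colourings obtained in this way are equivalent, because G−M is (k−1)-good. ∎

For (2), put k=q−1. There is a k-colouring with an empty class. Apply Lemma 4 with Z equal to that class and r=1. ∎

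## 4. Proof of Theorem A

The plan is to isolate small tight sets, and then peel each of them down to a graph built from nested odd cycles.

Write G/U for the graph obtained by contracting U and deleting the edges inside U. Write Ū for the complement of U. If Ū is empty, first add an isolated vertex.

**Lemma 5 (tight cuts).** Let G be k-colourable with Δ≤k−1, and let U be k-tight. If G/U and G/Ū are k-good, then so is G.

**Proof.** By C(1), it suffices to connect two k-colourings φ and φ′ using k+1 colours. Each gives distinct colours to the edges of ∂U, and so induces colourings of both contractions.

A swap in G/U lifts to swaps in G: if its chain contains the contracted vertex, also exchange the two colours on all edges inside U. This changes the induced colouring of G/Ū only by a permutation of the colours. The symmetric statement also holds.

First make φ agree with φ′ on G/U, and then on G/Ū. The two colourings now differ only inside Ū, by a permutation fixing every colour on ∂U. Exchanges outside U remove this difference. ∎

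A graph H is *factor-critical* if H−v has a perfect matching for every vertex v. Lovász [8] proved that these are exactly the graphs built from one vertex by successively adding ears of odd length. Contracting the first ear shows that, if H has more than one vertex, it has an odd cycle C such that H/C is factor-critical.

**Lemma 6.** Every factor-critical graph H has matchings M_v (v∈V(H)) with the following properties. Each M_v is a perfect matching of H−v. For any positive integers r_v, the multigraph Z formed by r_v copies of each M_v is k-good, where k=∑r_v.

**Proof.** The case of one vertex is trivial. Otherwise take C as above, and obtain matchings for H/C by induction.

For v∉C, the matching of H/C that misses v has one edge entering C, say at c. Add to it the perfect matching of the path C−c. For v∈C, take the matching that misses the contracted vertex, and add the perfect matching of C−v.

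Then Δ(Z)≤k−1 and V(C) is k-tight in Z. The graph Z/C is k-good by induction.

Now contract the complement of C to a vertex ∞. In any k-colouring of this graph, each class consists of the perfect matching of some path C−c, possibly together with an edge c∞. For each c, the number of such classes is k−d_{Z[C]}(c). The number of them that use an edge c∞ is the multiplicity of c∞.

So the k-colouring is unique up to permuting colours and parallel edges. By C(1), this graph is k-good. Apply Lemma 5. ∎

For an odd set U, define its *slack* to be k(|U|−1)/2−e(U).

**Lemma 7.** Fix N≥3. Let G be k-colourable with vertex set W∪{∞}, where W is k-tight and n=|W|≤N. Let p be the number of adjacent pairs of vertices in W. Suppose every vertex of W has degree at most k−h(n,p), where

h(n,p)=Np+N²(n−1)/4+2.

Then G is k-good.

**Proof.** Use induction on n+p. The case n=1 is trivial.

Fix a k-colouring. A colour missing at a vertex of W is also missing at ∞. So after deleting any r≤h(n,p)−2 classes, every vertex is still missed by some remaining class. By Lemma 4, it suffices to show that the remaining graph is (k−r)-good. The set W is (k−r)-tight in that graph.

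*Case 1: some adjacent pair in W has multiplicity less than N.* Delete the classes containing those edges. This decreases p and deletes fewer than N classes, so induction applies.

*Case 2: some odd U⊊W with |U|≥3 has slack less than N²/2.* Delete the classes that are not near-perfect on U. There are fewer than N²/2 of them, and U becomes tight.

In the two contractions along U, the sets W/U and U are tight. Each has at most n−2 vertices and at most p adjacent pairs. The vertex obtained by contracting U misses every colour that is missing in U. Since h(n,p)−N²/2=h(n−2,p), both contractions are good by induction. Apply Lemma 5.

*Case 3: neither of the above holds.* Every vertex of W is missed by a class that is near-perfect on W, so G[W] is factor-critical. Take the n matchings of Lemma 6.

Every adjacent pair in W has multiplicity at least n, so we may choose these matchings to be edge-disjoint. Their union Z is n-good, and every vertex of W has degree n−1 in Z.

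Put H=G[W]−E(Z). Then Δ(H)≤k−n−1, and W is (k−n)-tight in H. For odd U⊊W with |U|≥3,

e_H(U) ≤ k(|U|−1)/2 − N²/2 ≤ (k−n)(|U|−1)/2.

By C(1), H has a (k−n)-colouring.

Since W is tight, the missing sets in this colouring are pairwise disjoint. A vertex v misses k−1−d_{G[W]}(v) colours, which is at least the multiplicity of v∞. So the colouring extends to the edges at ∞.

Thus Z is the union of n classes of a k-colouring of G. Lemma 4 completes the proof. ∎

**Proof of Theorem A.** By C(2), only q=χ′+1 needs attention. Fix k, and put s=k^{3/4}+1 and N=⌊k^{1/4}⌋. We prove, by induction on the number of vertices, that every k-colourable graph G with Δ≤k−s is k-good.

If χ′≤k−1, apply C(2). Otherwise, since Δ≤k−2, part C(1) gives an odd set U with

e(U)>(k−1)(|U|−1)/2.

Its slack is less than |U|/2. Since 2e(U)≤(k−s)|U|, we get (s−1)|U|<k. Hence 3≤|U|≤N.

*Making U part of a tight set.* As long as two vertices of U lie in no common k-tight set, add an edge between them.

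Each addition lowers the slack of U by one and keeps all slacks nonnegative. So fewer than |U|/2 edges are added, and all degrees stay at most k−2. Call the result G⁺.

By C(1) and repeated use of Theorem B, every (k+1)-colouring of G is equivalent to the restriction of a k-colouring of G⁺. A swap in G⁺ restricts to a sequence of swaps in G. It therefore suffices to prove that G⁺ is k-good.

In G⁺, the union of two intersecting tight sets X and Y is tight. Suppose first that |X∩Y| is even. Then X∖Y and Y∖X are odd, and

e(X)+e(Y) ≤ e(X∖Y)+e(Y∖X)+∑_{v∈X∩Y}d(v) < k(|X|+|Y|−2)/2,

which is impossible. So |X∩Y| is odd, and

e(X∪Y) ≥ e(X)+e(Y)−e(X∩Y) ≥ k(|X∪Y|−1)/2.

It follows that U lies in a single tight set W of G⁺.

*Contracting W.* Tightness gives

k−|∂W| = ∑_{v∈W}(k−d_{G⁺}(v)) ≥ s|W|−|U| ≥ (s−1)|W|.

Hence |W|≤N and |∂W|≤k−s. The graph G⁺/W has fewer vertices than G and maximum degree at most k−s. It is k-good by induction.

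Now contract the complement of W. Every v∈W satisfies

k−d(v) ≥ s−N/2 ≥ N³+1−N/2 ≥ (3/4)N²(N−1)+2.

The last expression is at least h(|W|,p), since p≤N(N−1)/2. So this contraction is k-good by Lemma 7. By Lemma 5, G⁺ is k-good. ∎
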